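# Deterministic Dynamic Maximal Matching in Subpolynomial Worst-Case Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** The folklore algorithm maintains a maximal matching in a fully dynamic $n$-vertex graph deterministically, in $O(n)$ worst-case time per update. On dense graphs this worst-case bound has not been improved, and the best deterministic amortized bound is $n^{1/2+o(1)}$.

We give a deterministic algorithm with worst-case update time $O(n^\epsilon)$ for every fixed $\epsilon>0$, and hence one with worst-case update time $n^{o(1)}$.

The proof has three ingredients. First, every dense graph contains large subgraphs that satisfy Hall's condition robustly, and these can be found quickly. Second, such a subgraph can be kept perfectly matched under deletions while its vertex set changes slowly. Third, it can lend vertices to the rest of the graph, which lets us recurse even when degrees are very uneven.

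## 1 Introduction

A matching is *maximal* if every edge has a matched endpoint. The folklore algorithm keeps one under edge insertions and deletions by scanning the neighbors of the two vertices that a deletion leaves unmatched.

Roghani, Saberi and Wajc [RSW22] showed that a deterministic worst-case algorithm can improve on both its running time and its approximation ratio. Their matching, however, need not be maximal. Maximality is harder to keep than an approximation ratio. One deletion can destroy it, and a deterministic algorithm can be made to lose a matched edge in every update.

Randomized algorithms avoid this attack by assuming an oblivious adversary, and reach polylogarithmic or constant update time [BGS11, Sol16, BFH19]. Without that assumption, the first sublinear bound appeared only in 2025 [BBKS25], and the best is $n^{1/2+o(1)}$ [CKS26]. Both are amortized. The best deterministic worst-case bound is $O(\sqrt m)$ for $m$-edge graphs [NS13], which is linear in $n$ on dense graphs.

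### 1.1 Results

> **Theorem 1.1.** For every fixed $\epsilon>0$, there is a deterministic algorithm that maintains a maximal matching in an initially empty $n$-vertex graph, under edge insertions and deletions, with $O(n^\epsilon)$ worst-case update time. Letting $\epsilon$ decrease slowly with $n$ gives worst-case update time $n^{o(1)}$.

After each update the algorithm holds a pointer to a search tree that stores the matching, so mate queries take $O(\log n)$ time. As in the worst-case algorithm of [BFH19], this pointer may move between stored matchings. The number of matching edges that change per update is $O(n^\epsilon)$ amortized. We do not bound it in the worst case, and we do not reach polylogarithmic update time.

The matched vertices form a $2$-approximate vertex cover, which is therefore maintained in the same time. Maximality can also be added to other algorithms.

**Corollary 1.2.** Fix $\alpha\ge 1$ and $\epsilon>0$. Suppose an $\alpha$-approximate matching can be maintained deterministically in worst-case update time $T$. Then a matching that is both maximal and $(\alpha+\epsilon)$-approximate can be maintained deterministically in worst-case update time $O(T+n^\epsilon)$.

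With [GSSU22], this gives a maximal $(3/2+\epsilon)$-approximate matching in $O(m^{1/4}+n^\epsilon)$ worst-case time.

| Update time | Worst case | Deterministic | Reference |
|---|---|---|---|
| $O(n)$ | yes | yes | Folklore |
| $O(\sqrt m)$ | yes | yes | [NS13] |
| $\tilde O(n^{8/9})$ | no | yes | [BBKS25] |
| $\tilde O(n^{3/4})$ | no | no | [BBKS25] |
| $n^{1/2+o(1)}$ | no | yes | [CKS26] |
| $n^{o(1)}$ | yes | yes | **This work** |

*Table 1: Maximal matching without the oblivious adversary assumption.*

### 1.2 Our Approach in a Nutshell

**Pieces.** Like [BBKS25, CKS26], we keep a dense part of the graph matched and treat the sparse remainder separately. The difficulty is that the set of vertices used by the dense part can change with every update, and each change costs a neighborhood scan. We therefore extract *pieces*, which are bipartite subgraphs of degree about $D$ that stay perfectly matched on their own vertices. A piece gives up a vertex only about once per $D$ deletions, and these deletions pay for the scan.

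**Keeping a piece perfectly matched.** Pruning keeps Hall's condition robust. A chain of sparser subgraphs passes this robustness down to small degree. There, a hierarchical router finds short alternating cycles that replace deleted matching edges.

**Heavy vertices.** The remainder has small arboricity but may have vertices of large degree. We declare these *heavy*, discard most of their edges, and promise to keep them matched. Their neighbors may later join pieces. Each piece therefore leaves a few *ports* in the remainder. When a heavy vertex takes a vertex from a piece, a port takes that vertex's place. To the next level of the recursion, this looks like an edge between the heavy vertex and the port. Restricting such loans to well-spread sets keeps the piece robust.

**Batches.** We handle only a constant number of batches of updates, each in time roughly proportional to its size. Parameters may then deteriorate with every batch. Background rebuilding turns this into a worst-case bound.

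### 1.3 Related Work

For ratio $2+\epsilon$ without maximality, deterministic polylogarithmic worst-case time is known [Kis22].

We adapt several existing techniques:

- Our robustness condition is a sparse bipartite relative of robust expansion [KO13].
- The pruning procedure follows [NSW17, SW19], and its two-directional volume argument follows [BPS20].
- Regularizing by sampling both vertices and edges is in the spirit of [CJMM24].
- Hierarchical routers appear in [GKS17, CP25].
- The passage from batches to worst-case time is standard [NSW17, JS21, HLS24].

## 2 Preliminaries

**Conventions.** Fix an integer $\kappa\ge6$, and put
$$K=2^{\lceil(\log n)/\kappa\rceil},\qquad k=2\kappa .$$
We assume that $n$ is large in terms of $\kappa$. A quantity is *mild* if it is $n^{o(1)}$ for fixed $\kappa$, and $\hat O(x)$ denotes $x$ times a mild factor. Constants in $O(\cdot)$ may depend on $\kappa$, but **the exponent in $K^{O(1)}$ is an absolute constant**. We ignore rounding of polynomially large parameters.

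A *batch* consists of edge deletions followed by edge insertions. Most of the paper proves the following.

**Theorem 2.1.** A deterministic algorithm, starting from the empty graph, can process up to $k$ batches and hold a maximal matching after each. A batch of $b$ updates takes time $bK^{O(1)}$ and changes $\hat O(b)$ matching edges.

We use three known tools.

**Proposition 2.2** ([vdB+23]). An integral maximum flow in an $m$-arc network with polynomially bounded integer capacities can be computed deterministically in $m^{1+o(1)}$ time.

**Proposition 2.3** (Cut-matching game [KKOV07, CGL+20]). There is a deterministic $\hat O(N)$-time algorithm that plays $\Theta(\log n)$ rounds on an even number $N\le\mathrm{poly}(n)$ of terminals. In each round it names a bisection and receives an arbitrary perfect matching across it. In the union of these matchings, every set of $x\le N/2$ terminals is left by at least $\psi x$ edges, where $1/\psi$ is mild.

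This is the game of [KKOV07], played with the procedure CutOrCertify of [CGL+20]. Extra rounds only add edges, so we fix the number of rounds in advance.

**Proposition 2.4** (Conditional expectations [Rag88]). Let $Z_1,Z_2,\dots$ be independent variables with explicitly listed finite distributions. Consider polynomially many sums $Y=\sum_i f_i(Z_i)$ with $f_i\in[0,1]$. In time near-linear in this description, one can deterministically fix the $Z_i$ so that every sum is within $O(\sqrt{\mathbb E[Y]\log n}+\log n)$ of its expectation.

The word *sample* always refers to this deterministic procedure, and the sums are said to be *tracked*.

## 3 Identifying Robust Pieces

**Definition 3.1.** A bipartite multigraph with sides $L,R$ is *balanced* if $|L|=|R|$. We write $p$ for this common size. A *split* is a pair $X\subseteq L$, $Y\subseteq R$ with $|X|+|Y|=p$, and its *size* is $\min(|X|,|Y|)$. The graph is *$\rho$-robust* if every split satisfies $e(X,Y)\ge\rho\cdot\mathrm{size}(X,Y)$.

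For $\rho>0$ and $p\ge2$, a $\rho$-robust graph has minimum degree at least $\rho$. By Hall's theorem it has a perfect matching.

**Observation 3.2.** A $\rho$-robust graph remains $\rho/2$-robust after either of the following operations:

- deleting at most $\rho/2$ edges at each vertex;
- deleting a balanced vertex set $W$ into which each vertex has at most $\rho/2$ edges.

*Proof.* The first is immediate. For the second, assume $|X|\le|Y|$ and apply robustness to $(X,\,Y\cup(W\cap R))$. ∎

### 3.1 Testing robustness

**Lemma 3.3.** Let $B$ be balanced with maximum degree at most $\Delta$. Let $\rho\le\Delta$ with $\Delta/\rho$ mild, and let $D\ge K$ and $z\ge0$. In time $\hat O(|E(B)|+pD)$ we can find one of the following.

1. A split of size more than $z$ with $e(X,Y)<\rho\cdot\mathrm{size}(X,Y)$.
2. A $D'$-regular multigraph $A$ on the same vertices, where $D'=\Theta(D\log n)$. It is $D'/\Gamma$-robust for a mild $\Gamma$ independent of $z$. It consists of $O(zD\log n)$ *fake* edges and $O(\lceil D/\rho\rceil\log n)$ copies of each edge of $B$.

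*Proof.* Let $s=2\lfloor\rho D/(4\Delta)\rfloor$ and $c=\lceil8D/\rho\rceil$. Place $s$ terminals on each vertex of $L$ and play the game of Proposition 2.3.

Given a bisection, let $\tau_1(u),\tau_2(u)$ count the terminals at $u$ on its two sides. For $i=1,2$ we seek a multigraph $y_i$ with at most $c$ copies of each edge of $B$, degree $D+\tau_i(u)$ at each $u\in L$, and degree $D+s/2$ throughout $R$. This is a maximum flow problem.

Suppose the flow falls short by $f>0$. A minimum cut gives $X\subseteq L$ and $Y\subseteq R$ with
$$c\cdot e(X,Y)+f\le(D+s/2)g+s\mu/2,$$
where $g=|X|+|Y|-p$ and $\mu=\min(|X|,p-|X|)$. There are two cases.

- If $g\le0$, then $|g|\le s\mu/(2D)$, $e(X,Y)\le\rho\mu/32$ and $f\le D\mu$. Adding $|g|$ vertices to $Y$ gives a split of size $\mu$ and adds at most $\rho\mu/4$ edges.
- If $g>0$, removing $g$ vertices gives a split of size $\mu'=\min(|X|,|Y|,\lfloor p/2\rfloor)$. Since $g,\mu\le3\mu'$, the right side is at most $5D\mu'$. Hence $e(X,Y)\le5\rho\mu'/8$.

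Either way we get a violating split of size at least $f/(5D)$. We return it if $f>5Dz$. Otherwise we complete $y_i$ with $f$ fake edges.

View $y_1-y_2$ as a flow. Its net outflow is $\tau_1(u)-\tau_2(u)$ at $u\in L$ and zero on $R$. It thus decomposes into edge-disjoint paths of $y_1+y_2$ that match the two sides of the bisection. This matching is our answer in the game.

Let $A$ be the sum of $y_1+y_2$ over all rounds. Each term is $(2D+s)$-regular. For a split $(X,Y)$, at least $\psi s\cdot\mathrm{size}(X,Y)$ of the paths leave $X\cup(R\setminus Y)$. By regularity, exactly $2e_A(X,Y)$ edges leave this set. So $A$ is $\psi s/2$-robust. ∎

### 3.2 Pruning

For an edge weighting $y$, write $y(v)$ for the total weight at $v$. The next lemma is a local flow computation, proved in Appendix A.

**Lemma 3.4 (Local repair).** Let $B$ be balanced with maximum degree at most $\Delta=\hat O(D)$. Let $y$ be a nonnegative integer weighting of $L$–$R$ edges, not necessarily edges of $B$. Let $\gamma\le1$, and let $c,\eta$ be positive integers, with $1/\gamma$, $c$ and $D/\eta$ mild.

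We are given integer demands $t(u)\le(1+\gamma)D$ on $L$, and a cap $T\in[D,2D-\eta]$ with $y(w)\le T$ on $R$. Put $f=\sum_u(t(u)-y(u))^+$, and suppose the vertices contributing to $f$ are listed. In time $\hat O(f)$ we can compute an integer weighting $y'\geq 0$ with these properties.

1. It differs from $y$ on $\hat O(f)$ edges. It exceeds $y$ only on edges of $B$, and by at most $c$ per edge.
2. $y'(w)\le T+\eta$ on $R$, and $y'(u)\le\max(y(u),t(u))$ on $L$.
3. If $f'=\sum_u(t(u)-\eta-y'(u))^+$ is positive, we also obtain $X\subseteq L$ and $X'\subseteq R$ with
$$\frac{f'}{2D}\le|X|=|X'|\le\frac f\eta,\qquad e_B(X,R\setminus X')\le\Big(\frac{2D}c+3\gamma\Delta\Big)|X|.$$

Let $A$ be $D$-regular and $\rho$-robust. Let $A^\circ$ be what survives after deleting some edges and a balanced set of vertices, and put $\mathrm{lost}(u)=D-\deg_{A^\circ}(u)$.

A *left $(\beta,\zeta)$-witness* is a nonnegative integer weighting $y$ of edges between surviving vertices, with $y(w)\le D+\zeta$ on $R$. Its *deficiency* is
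$$\sum_{\text{surviving }u\in L}\big(D+\lceil\beta\,\mathrm{lost}(u)\rceil-\zeta-y(u)\big)^+ .$$
Right witnesses are defined symmetrically.

**Lemma 3.5.** Let $\beta\le1$ and $\zeta\le\beta\rho/4$. Let $y^L,y^R$ be left and right $(\beta,\zeta)$-witnesses of deficiency at most $f$. Then every split of the surviving vertices satisfies
$$(e_{A^\circ}+y^L+y^R)(X,Y)\ge(\beta\rho/2)\cdot\mathrm{size}(X,Y)-f .$$

*Proof.* Say $|X|\le|Y|$. Exactly $|X|$ surviving vertices of $R$ lie outside $Y$. Therefore
$$y^L(X,Y)\ge\beta\,\mathrm{lost}(X)-2\zeta|X|-f .$$
Robustness of $A$ gives $e_{A^\circ}(X,Y)\ge\rho|X|-\mathrm{lost}(X)$. Add $\beta$ times this inequality to the first. ∎

**Lemma 3.6 (Pruning).** Let $A$ be $D$-regular and $\rho$-robust, with $D\ge K$ and $D/\rho$ mild. There is a mild $\Gamma$ for which the following holds. Given up to $k$ batches with at most $pD/\Gamma$ edge deletions in total, we can discard balanced vertex sets so that $A^\circ$ is $D/\Gamma$-robust after each batch. A batch of $b$ deletions discards at most $\Gamma b/D$ vertices and takes time $\hat O(Kb)$.

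*Proof.* We keep a left and a right witness supported on $A^\circ$. Initially both equal $A$. The work is done in *phases*, each of which divides a bound $f$ on the deficiencies by $K$. So $O(\kappa)$ phases per batch bring them to zero, and there are at most $s^*=O(\kappa^2)$ phases overall.

After phase $s$, the witnesses have parameters $(\beta_s,s\eta)$ and weights at most $c_s$. Here $\beta_0=c_0=1$ and
$$\rho_s=\frac{\beta_s\rho}{6c_s},\quad\gamma_s=\frac{\rho_s}{24D},\quad\beta_{s+1}=\frac{\gamma_s}2,\quad c_{s+1}=c_s+\Big\lceil\frac{16D}{\rho_s}\Big\rceil,\quad\eta=\Big\lfloor\frac{\beta_{s^*}\rho}{4s^*}\Big\rfloor .$$
All of $c_s$, $1/\beta_s$ and $D/\eta$ are mild. Deleting an edge raises a deficiency by at most $c_s+1$, so a batch starts with $f=\hat O(b)$. By Lemma 3.5, at the start of phase $s+1$ every split of $A^\circ$ satisfies
$$e(X,Y)\ge\rho_s\cdot\mathrm{size}(X,Y)-f.\tag{1}$$
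When $f=0$ this is the robustness we claim.

In phase $s+1$ we apply Lemma 3.4 to both witnesses. We use $B=A^\circ$, $\gamma=\gamma_s$, $c=c_{s+1}-c_s$, cap $D+s\eta$, and demands $D+\lceil\beta_{s+1}\mathrm{lost}(u)\rceil-s\eta$. If both new deficiencies are at most $f/K$, the phase ends.

Otherwise we obtain sets $X,X'$ on opposite sides, with $|X|=|X'|\ge f/(2KD)$, such that at most $\rho_s|X|/4$ edges go from $X$ to vertices outside $X'$. We undo the repairs, discard $X\cup X'$, and try again.

To bound what the phase discards, let $x_L$ and $x_R$ be the total sizes of the sets $X$ lying in $L$ and in $R$. Say $x_L\ge x_R$. Let $\hat X,\hat X'$ be the unions of the pairs $X,X'$ with $X\subseteq L$.

Consider an edge $uw$ from $\hat X$ to $R\setminus\hat X'$, present at the start of the phase. If $w$ was still present when $u$ was discarded, the edge was counted among those leaving the set containing $u$. Otherwise it was counted among those leaving an earlier set $X\subseteq R$ containing $w$. Thus
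$$e(\hat X,R\setminus\hat X')\le\rho_s(x_L+x_R)/4\le\rho_sx_L/2 .$$
By (1), $x_L\le2f/\rho_s$, provided $x_L$ is at most half a side.

This proviso holds by induction on the attempts. If $O(f/\rho_s)$ vertices have been discarded so far, the deficiencies are still $\hat O(f)$. The next set therefore has size $\hat O(f/D)$. For large enough $\Gamma$, these amounts are far below $p$.

So the phase discards $\hat O(f/D)$ vertices. It makes $\hat O(K)$ attempts, each taking time $\hat O(f)$. ∎

### 3.3 Extracting pieces

A *piece of degree $D$* in a graph is a balanced multigraph made of at most $\Gamma_0$ copies of each edge, with maximum degree at most $D$, that is $D/\Gamma_0$-robust. The mild quantity $\Gamma_0$ is fixed by the next lemma.

**Lemma 3.7.** Let $\delta_1\ge\delta_2\ge K^3$ and $m\ge K\delta_1$. Consider a simple bipartite graph with sides $U_1,U_2$ and at least $m/\log^3n$ edges. Suppose each $U_i$ has at most $2m/\delta_i$ vertices, all of degree at most $2\delta_i$.

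We can find vertex-disjoint pieces, with degrees in $[\delta_2/\Gamma_0,\delta_2\Gamma_0]$, that have at least $m/(\delta_1\Gamma_0)$ vertices in total. For each set $N$ in a given polynomial-size family of subsets of $U_2$, the pieces contain at most $2|N|\delta_2/\delta_1+O(\log n)$ vertices of $N$. The time is $K^{O(1)}$ times the sum of $m$ and the total size of the family.

*Proof.* Sample $U_2$ at rate $\delta_2/\delta_1$. Track the family, the degrees in $U_1$, and the numbers of vertices and edges. We are left with at most $\nu=\Theta(m/\delta_1)$ vertices, maximum degree at most $\delta=\Theta(\delta_2)$, and at least $\alpha\delta\nu$ edges, where $\alpha=\Omega(1/\log^3n)$. We now apply the following recursive procedure.

*Regularize.* Repeatedly remove vertices of degree below $\alpha\delta/2$. At least $\alpha\nu$ vertices remain. Put $\gamma=\alpha/2$ and $y_u=\deg(u)/\delta\ge\gamma$.

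Sample each vertex $u$ with probability $y_u$. Track the number of sampled vertices and, for each $u$, the sum of $\gamma/y_w$ over its sampled neighbors $w$. This sum has expectation $\gamma\deg(u)$.

Next sample each remaining edge $uw$ with probability $\gamma^2/(y_uy_w)$, tracking degrees. All degrees become $(1\pm K^{-1/2})\gamma^2\delta$.

After trimming the larger side, we have a balanced graph with $p=\Omega(\alpha^2\nu)$, maximum degree at most $D=\Theta(\alpha^2\delta)$, and at least $(1-\lambda)Dp$ edges, where $\lambda=O(K^{-1/2})$.

*Cut.* Let $K_0=2^{\sqrt{\log n}}$ and $\rho=D/(16K_0\log n)$. Keep an ordered partition into balanced parts, starting with one part. While some part $(L',R')$ has sides larger than $p/K_0$, apply Lemma 3.3 to it with $\Delta=D$ and $z=p/\Gamma'$, for a sufficiently large mild $\Gamma'$.

If the lemma returns $A$, delete its fake edges using Lemma 3.6. By the choice of $\Gamma'$, at least half of $A$ survives. Output the result as a piece and end this branch.

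If it returns a split $(X,Y)$, replace the part by $(X,R'\setminus Y)$ followed by $(L'\setminus X,Y)$. This happens at most $\Gamma'$ times, since both new parts have sides larger than $z$.

*Recurse.* Suppose all parts become small. Charging each split to its smaller side shows that at most $\rho p\log n$ edges go from the $L$-side of a part to the $R$-side of a later part. The graph is nearly regular, so at most $\rho p\log n+\lambda Dp$ edges cross any fixed position of the order in the opposite direction.

Group consecutive parts into at most $K_0+1$ intervals, each with sides of size at most $2p/K_0$. At least $3Dp/4$ edges lie inside intervals. Hence the intervals of average degree at least $D/4$ contain at least half the vertices. Recurse on each of them, now with constant $\alpha$.

The recursion has depth $O(\sqrt{\log n})$. Each level after the first loses only a constant factor in the degree and in the total number of vertices. In particular the degrees stay above $K^2$, so every branch ends with a piece. That piece covers an $\Omega(1/K_0)$ fraction of its branch. All losses are mild. ∎

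## 4 Piece Maintenance

### 4.1 Spread sets

Let $q$ be a mild parameter, fixed in Section 4.2. Identify vertices with $1,\dots,n$. Let $\Pi$ be the set of the first $q\log^2n$ primes, and let $Q$ be the next prime.

A *seed* is a triple $\sigma=(\pi,a,a')\in\Pi\times\mathbb Z_Q^2$, so the number of seeds is mild. Given *shifts* $\xi(u)\in\mathbb Z_Q$, define
$$S_\sigma=\{u:\ (\xi(u)+a+a'\cdot(u\bmod\pi))\bmod Q<\lceil Q/q\rceil\}.$$

**Lemma 4.1.** For any shifts and any set $N$ of at least $K$ vertices, at least half the seeds satisfy $|N\cap S_\sigma|\ge|N|/(2q)$.

*Proof.* For a uniform seed, each vertex lies in $S_\sigma$ with the same probability $r\in[1/q,2/q]$. Given $\pi$, vertices with different residues do so independently. Two vertices have equal residues for at most $\log n$ primes. So the variance of $|N\cap S_\sigma|$ is at most $r|N|+r|N|^2/(q\log n)$. Chebyshev's inequality finishes the proof. ∎

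**Theorem 4.2.** There are mild $q$ and $\Gamma_1$ with the following property. Let $P$ be a piece of degree $D\ge K^3$ with sides of size $p$. In time $pDK^{O(1)}$ we can choose shifts for its vertices, so that each side has at least $p/(2q)$ vertices in each $S_\sigma$, and build a data structure for up to $k$ batches. Each batch has two parts.

1. The structure receives $b$ edge deletions and $x$ vertex removals, where $b+xD\le pD/\Gamma_1$. It discards a balanced set of $\hat O(x+b/D)$ vertices that includes the removed ones. At most $p/(8q)$ vertices are discarded over all batches.
2. It receives $x'$ changes to a balanced set $\mathrm{Out}$ of at most $p/2$ surviving vertices. This set must lie in a union of at most $\log^2n$ sets $S_\sigma$. The structure updates a perfect matching of the surviving vertices outside $\mathrm{Out}$, using undeleted edges of $P$.

The batch takes time $(b+xD+x')K^{O(1)}$ and changes $\hat O(b+x+x')$ matching edges. Computing the first matching is included in the building time.

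The next two subsections prove this theorem.

### 4.2 A sparse robust subgraph

**Preprocessing.** Let $r$ be the largest integer with $D/K^r\ge K$. We build a tree of depth $r$ whose nodes are regular robust multigraphs. The root $A_0$ comes from Lemma 3.3 applied to $P$ with $z=0$. The lemma cannot return a split, because $P$ is robust.

Graphs at depth $j$ have degree $D_j=\Theta((D/K^j)\log n)$ and robustness $\rho_j$, with $D_j/\rho_j$ mild. To build the children of a graph at depth $j-1$, apply Lemma 3.3 repeatedly with degree parameter $D/K^j$ and $z=0$. After each application, delete the edges used from a working copy of the parent. Stop before any vertex loses more than $\rho_{j-1}/2$ edges.

By Observation 3.2 all these applications succeed. They yield $K/\hat O(1)$ children. So depth $j$ contains $D/\hat O(D_j)$ graphs, which together contain a mild number of copies of each edge of $P$.

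Now sample the shifts uniformly. Track the size of each $S_\sigma$ on each side. Also track, in each graph of the tree, the number of edges from each vertex into each $S_\sigma$, scaled by the mild multiplicity. At depth $j$ this number becomes $O(D_j/q)$.

**Updates.** We run Lemma 3.6 on $A_0$, and call the surviving graph $B_0$. To remove a vertex we delete all its edges, which forces it to be discarded. Choosing $\Gamma_1$ large gives part 1 of the theorem.

For each $j\ge1$ we keep one *current* graph $A_j$ of depth $j$, restricted to the surviving vertices. We also keep two witnesses for it, initially equal to $A_j$. Treating weights as multiplicities, put $B_j=A_j^\circ+y^L+y^R$.

**Lemma 4.3.** In time $\hat O(K(b+xD))$ per batch we can ensure the following for every $j$. The graph $B_j$ has maximum degree at most $5D_j$ and mild multiplicities. It is $\rho'_j$-robust with $D_j/\rho'_j$ mild. Each vertex has $\hat O(D_j/q)$ edges of $B_j$ into each $S_\sigma$. The mild factors in these properties do not depend on $q$.

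*Proof.* This holds for $j=0$. We update $j=1,\dots,r$ in order. Put
$$\gamma=\frac{\rho'_{j-1}}{30D_{j-1}},\qquad\beta=\frac\gamma2,\qquad c=\Big\lceil\frac{8KD_j}{\rho'_{j-1}}\Big\rceil,\qquad\eta=\Big\lfloor\frac{\beta\rho_j}{8k}\Big\rfloor .$$
After each batch the witnesses will have parameters $(\beta,\zeta)$ and deficiency zero. The value $\zeta$ grows by at most $2\eta$ per batch. Lemma 3.5 then gives $\rho'_j=\beta\rho_j/2$.

Remove the deleted edges and discarded vertices. This creates deficiency $f=\hat O(b+xD)$.

If $f>p\eta/4$, switch to the depth-$j$ graph that has suffered the fewest edge deletions, found using a priority queue. Reset both witnesses to its surviving part, and reset $\zeta$ to zero. By averaging, this graph has lost $\hat O(pD_j/\Gamma_1)$ edges, counting those at discarded vertices. For large $\Gamma_1$ the new deficiency is at most $p\eta/4$. The switch costs $\hat O(pD_j)=\hat O(f)$.

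Multiply each witness, its demands, its cap and $\eta$ by $K$. Apply Lemma 3.4 with $B=B_{j-1}$ and degree parameter $KD_j$. Its third outcome would give a split of size at most $p/4$ with at most $\frac34\rho'_{j-1}$ times that many edges. This contradicts the robustness of $B_{j-1}$, so no deficiency remains.

Divide by $K$, and round the changed weights up or down by sampling. Track the weight at each vertex, and the weight from each vertex into each $S_\sigma$. The errors are $O(\sqrt{D_j}\log n)$, which is below both $\eta$ and $D_j/q$.

Each witness has weight at most $2D_j$ at every vertex. In one batch, the weight from a vertex into $S_\sigma$ grows by at most $(c/K)\,\hat O(D_{j-1}/q)+D_j/q=\hat O(D_j/q)$. The weight of an edge grows by at most $c$ times its multiplicity in $B_{j-1}$. Since $k$ and $r$ are constants, the lemma follows. ∎

Fix $q$ so that each vertex has at most $\rho'_r/(2\log^2n)$ edges of $B_r$ into each $S_\sigma$, and then fix $\Gamma_1$. By Observation 3.2, the graph $H=B_r-\mathrm{Out}$ is $\rho'_r/2$-robust. Its maximum degree is $\hat O(\rho'_r)$ and at most $K^3$.

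### 4.3 Repairing the perfect matching

Call the vertices of $H$ *active*. In part 2 of a batch, first remove from the matching all deleted edges and all edges with an inactive endpoint. Then pair up the unmatched active vertices arbitrarily, across the two sides.

Call every matched edge and every such pair a *node*, and call the latter *virtual*. An *arc* from node $(u,w)$ to node $(u',w')$ is an undeleted edge $uw'$ of $P$. *Flipping* a directed cycle replaces its nodes by its arcs. It removes every virtual node on the cycle and creates none.

Let $\mathcal D$ be the digraph formed by the arcs that lie in $H$, and let $N=\Theta(p)$ be its number of nodes. A node set $A$ defines a split, consisting of the $L$-ends of $A$ and the $R$-ends of the other nodes.

Robustness therefore makes $\mathcal D$ *expanding*, whatever the current matching is. This means that, for some $\phi$ with $1/\phi$ mild, every set $A$ has at least $\phi\min(|A|,N-|A|)$ out-neighbors outside $A$, and as many in-neighbors.

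The *congestion* of a family of paths is the largest number of them through one node. The next lemma is proved in Appendix B.

**Lemma 4.4.** An expanding digraph with $N$ nodes and arc set $E$ has mild diameter. Moreover, the following path families can be found with mild length and mild congestion.

1. Let $A_1,\dots,A_\ell$ be disjoint and $B_1,\dots,B_\ell$ be disjoint, with $|A_i|\le|B_i|$. In time $\hat O(\ell|E|)$ we find paths that map each $A_i$ injectively into $B_i$.
2. Let $A\subseteq Z$ with $|Z|\le N/2$. We find a path from each node of $A$ to a node outside $Z$, in time $\hat O(|Z|)$ times the maximum degree. The same holds for paths in the reverse direction. We call these paths *escapes*.

Let $f_0$ be the number of deleted edges plus the number of vertices that became active or inactive in this batch.

**Large batches.** Suppose $f_0\ge p/K^6$, or the piece is new. Since the diameter is mild, every virtual node lies on a cycle of mild length. So a matching that is not perfect always has an augmenting path of mild length. A mild number of Hopcroft–Karp phases therefore makes it perfect, with $\hat O(f_0)$ changes. We then build the following router from scratch. The total time is $pK^{O(1)}$.

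**The router.** Choose a *root group* of $K^t$ nodes, with $t$ maximal. Recursively divide each group into $K$ equal children, down to singletons.

Each non-singleton group $G$ gets an expanding digraph $\mathcal D_G$ containing its nodes. For the root this is $\mathcal D$. To obtain the digraphs of the children of $G$, play the game of Proposition 2.3 on all of them simultaneously. Answer each round by applying Lemma 4.4(1) in $\mathcal D_G$ twice, once in each direction across the bisections.

Each child's digraph then has all in-degrees and out-degrees equal and $O(\log n)$, and contains an undirected expander. Equally many arcs cross any cut in both directions, so it is expanding. The depth is constant, so all arcs of all these digraphs correspond to walks in $\mathcal D$ of mild length and mild total congestion.

For each ordered pair of children $G_a,G_b$ of $G$, use Lemma 4.4(1) in $\mathcal D_G$ to find a bijection $\pi_{ab}:G_a\to G_b$. Store a walk in $\mathcal D$, called a *link*, from each $z\in G_a$ to $\pi_{ab}(z)$. Links have mild length and congestion $\hat O(K^2)$.

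Finally, give every node two *tethers*: a walk to the root group and a walk from it. Applying Lemma 4.4(1) to $O(K)$ sets of nodes in turn gives tethers of mild length and congestion $\hat O(K)$.

A stored walk *breaks* when one of its nodes leaves the matching or one of its edges is deleted. Each node and edge lists the walks through it.

**Live nodes.** Small batches are processed in *steps*. There are at most $s^*=O(\kappa^2)$ steps overall, numbered $s=1,2,\dots$.

A singleton group is *live* until its node leaves the matching or a link starting at it breaks. The live set of a larger group $G$ is the union of its children's live sets. However, if during step $s$ this union falls below $(1-s/(4s^*))|G|$, the live set becomes empty for good.

The threshold drops with each step. So a group that is emptied in step $s$ lost at least $|G|/(4s^*)$ nodes from its children's live sets during that step. By induction on the height, the root's live set loses $O(1)$ nodes per singleton that dies in the same step.

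Any two nodes $x,y$ in the live set of $G$ are joined by a walk of $O(1)$ unbroken links. If they lie in the same child, recurse. Otherwise say $x\in G_a$ and $y\in G_b$. The live sets of both children have density at least $3/4$. Hence some $z$ is live in $G_a$ while $\pi_{ab}(z)$ is live in $G_b$. Recursively join $x$ to $z$ and $\pi_{ab}(z)$ to $y$. We keep a list of such $z$ for each pair $a,b$, at cost $\hat O(K)$ per loss.

A node is *good* if it has two unbroken tethers whose far ends are live in the root. Let $Z$ be the set of the other nodes. Between steps, all nodes are good.

**Small batches.** Each step has a budget $f$, and the first has $f=O(f_0)$. A step starts with at most $f$ virtual nodes and ends with at most $f/K$. The next step has budget $f/K$, and we stop when the budget is below $1$. The damage done by the batch itself is processed in the first step.

At the start of a step, add all virtual nodes to $Z$. While more than $f/K$ virtual nodes remain, perform the following round.

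1. Compute escapes from and to all virtual nodes, using Lemma 4.4(2).
2. Go through the virtual nodes. Suppose a node is still present, its two escapes are unbroken, and their far ends are still good. Its escapes, two tethers and $O(1)$ links then form a closed walk of mild length through it. Shorten this walk to a cycle through the node, and flip the cycle.

Each flip removes a virtual node, so a step changes $\hat O(f)$ nodes. These changes, and the deletions, break $\hat O(K^2f)$ links and $\hat O(Kf)$ tethers. The root therefore loses $\hat O(K^2f)$ live nodes, and $\hat O(K^3f)$ nodes enter $Z$. Since $f=O(p/K^6)$, the root is not emptied and $|Z|\le N/2$.

In a round, each virtual node is either removed or has an escape through a node that was removed or entered $Z$ during that round. Escapes have mild congestion. So the numbers of virtual nodes, summed over all rounds, total $\hat O(K^3f)$. There are thus $\hat O(K^4)$ rounds, each taking time $fK^{O(1)}$.

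At the end of the step, compute escapes for all of $Z$. Extend them by the tethers of their good endpoints, and use the results as new tethers. This multiplies the length and congestion of tethers by a mild factor, which is harmless over $O(1)$ steps. Theorem 4.2 follows. ∎

## 5 Reducing the Degree

We recurse on a more general problem.

**Definition 5.1.** A *$(\Delta,h,\lambda)$-instance with $j$ classes* is a simple graph whose vertices have classes in $\{1,\dots,j,\infty\}$. Vertices of finite class are *heavy*, and the others are *light*. Each edge is either *plain*, joining two light vertices, or an *option*, directed from a heavy vertex to a vertex of larger class. We require that:

- each vertex has at most $\Delta$ plain edges;
- each heavy vertex has between $h$ and $2h$ outgoing options;
- each vertex is the head of at most $h/\lambda$ options.

A *solution* is a matching that covers every heavy vertex and at least one endpoint of every plain edge.

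These conditions must hold after every batch. A change of class is encoded by deleting all edges at the vertex and inserting its new ones.

Put $J=\kappa-4$ and $\Lambda=(q\Gamma_0\log n)^4$. For $0\le j\le J$ we maintain a $(\Delta_j,h_j,\Lambda_j)$-instance $I_j$ with $j$ classes, where
$$\Lambda_j=\Lambda^{J+1-j},\qquad\Delta_0=h_0=n,\qquad\Delta_{j+1}=\frac{6\Lambda_j\Lambda\Delta_j}K,\qquad h_{j+1}=\frac{h_j}{K\Lambda}.$$
Both $\Delta_j$ and $h_j$ are $K^{\kappa-j\pm o(1)}$. The instance $I_0$ is the input graph with all vertices light, so its solutions are the maximal matchings.

**Lemma 5.2.** Let $j<J$. A batch of $b$ changes to $I_j$ can be turned into a batch of $\hat O(b)$ changes to $I_{j+1}$ in time $bK^{O(1)}$. Given the resulting $b'$ changes to a solution of $I_{j+1}$, we can update a solution of $I_j$ with $\hat O(b+b')$ changes, in time $(b+b')K^{O(1)}$.

The rest of this section proves the lemma. Write $\Delta=\Delta_j$, $h=h_j$ and $h'=h_{j+1}$, and put $d=h/(\Lambda_jK)$. Then $d\ge K^{4-o(1)}$ and $\Delta/d=\hat O(K)$.

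### 5.1 Pieces and ports

We keep vertex-disjoint pieces in $I_j$, each maintained by Theorem 4.2. Each piece has a *stage* in $\{1,\dots,j,\infty\}$.

- A piece of finite stage $i$ is made of options. Its first side has class $i$, and its second side has a single larger class.
- A piece of stage $\infty$ is made of plain edges.

Each side of a new piece is divided into $\lfloor p/K\rfloor$ *bundles* of at most $2K$ vertices. Each bundle has its own *port*, which is a vertex on the same side and lies in $S_{\sigma_0}$, for a fixed seed $\sigma_0$.

The *pool* consists of the ports and the vertices in no piece. The *image* of a pool vertex is itself. The image of any other vertex is the port of its bundle. A vertex and its image have the same class.

**Appointing ports.** For each bundle that lacks a port, set aside $\lfloor K/(4q)\rfloor$ non-port vertices of $S_{\sigma_0}$ on its side, using disjoint sets for different bundles. Enough exist, since $p/(2q)-p/(8q)-p/K\ge p/(4q)$. Sample one vertex from each set. For every vertex of $I_j$, track the numbers of plain edges and of options it receives from the new ports.

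We do this for many pieces at once, at most twice per stage in each batch. Call an edge *old* for a port if it was present when the port was appointed. Then:

**(P)** Each vertex has $O(q\Delta/K)$ plain edges that are old for a port at their other end. It is the head of $O(qd)$ options that are old for a port at their tail.

We also keep the following invariant.

**(R)** Each heavy pool vertex has at least $h/4$ *reserved* options. Each vertex is the head of $O(qd)$ reserved options.

A heavy vertex reserves all its options when it is appointed as a port.

**Processing a batch.** A vertex is *dirty* if at least $d$ of its edges change in the batch. This includes every vertex that changes class. Dirty vertices leave their pieces at once and lose their reservations. We then process the stages $i=1,\dots,j,\infty$ in order.

First, report to each stage-$i$ piece its deleted edges and the vertices that have left it. If this exceeds the limit in Theorem 4.2, dissolve the piece. Otherwise its discarded vertices leave it, and we replace the missing ports. Vertices that leave in either way are *released*, unless they have already joined another piece.

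Next, let $A$ be the set of class-$i$ vertices that are dirty or released and lie in no piece. We create new stage-$i$ pieces as described below, and then appoint their ports.

**Finite stages.** Call a vertex *blocked* if it lies in a piece of stage at most $i$. An option of $v\in A$ is *cheap* in either of two cases:

- its head receives at most $d$ options from $A$;
- its head is blocked, and the option was inserted after the head joined its piece.

Repeat the following until $A$ is empty.

1. While some $v\in A$ has at least $h/2$ cheap options, let $v$ reserve them and leave $A$.
2. If $A$ is nonempty, consider the non-cheap options from $A$ to unblocked heads. Group their heads by class and by the range $(\delta,2\delta]$ containing their number of options from $A$. Let $U_2$ be the group receiving the most such options. Apply Lemma 3.7 with $U_1=A$, $\delta_1=h$, $\delta_2=\delta$ and $m=2h|A|$. Its family contains, for each heavy vertex, the heads of its options in $U_2$. Remove the vertices of the new pieces from $A$ and from any later-stage piece.

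We claim that in step 2 each $v\in A$ has at least $h/4$ non-cheap options to unblocked heads. Given this, the hypotheses of Lemma 3.7 hold, noting that $\delta\ge d/2$ and $|A|>d$. Each iteration then removes a $1/\Gamma_0$ fraction of $A$, so there are $O(\Gamma_0\log n)$ iterations.

To prove the claim, consider a non-cheap option of $v$ with a blocked head. The head has class larger than $i$, so it lies on the second side of its piece. The option was present when the head joined that piece.

Since $\delta\le h/\Lambda$, each earlier use of Lemma 3.7 at a finite stage took $O(h/\Lambda)$ heads of options that $v$ had at the time. By induction there have been $O(\Gamma_0\log n)$ such uses, so they account for at most $h/4$ options. As $v$ has at least $h$ options and fewer than $h/2$ cheap ones, the claim follows.

Invariant (R) holds as well. A reserving vertex starts with at least $h/2$ reserved options and loses fewer than $d$ per batch while it is not dirty. On the receiving side:

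- Cheap options of the first kind add at most $d$ at any head per stage, because $A$ only shrinks.
- Those of the second kind number at most $kd$ at any head, because the head was not dirty when they were inserted.
- Reservations by ports are bounded by (P).

**Stage $\infty$.** Let $F$ consist of the plain edges that touch $A$ and have both ends in no piece. While the $d$-core of $F$ is nonempty, let $m$ be its number of edges, and take a bipartition cutting at least half of them.

Group the vertices of each side by their degree in the core, in ranges $(\delta,2\delta]$. Choose the pair of groups spanning the most edges. Apply Lemma 3.7 to this pair, and remove the vertices of the new pieces from $F$. The condition $m\ge K\delta_1$ holds because a vertex of degree above $\delta_1$ has that many neighbors of degree at least $d$.

Each iteration removes a $d/(2\Delta\Gamma_0)$ fraction of the core's vertices, so there are $\hat O(K)$ iterations. At the end, $F$ can be oriented with out-degree at most $d$.

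**Cost.** Call a vertex *touched* if, in this batch, it is dirty, joins or leaves a piece, or is appointed as a port.

At most $2b/d$ vertices are dirty. Every piece has degree at least $d/(2\Gamma_0)$. So a piece that is told of $b_P$ deletions and $x$ departures releases $\hat O(x+b_P/d)$ vertices, whether or not it is dissolved.

The new pieces of a stage have at most $2|A|$ vertices, because each has a perfect matching whose edges all touch $A$. There are $O(1)$ stages, so $\hat O(b/d)$ vertices are touched. The time is $\Delta K^{O(1)}$ per touched vertex and $K^{O(1)}$ per change, which is $bK^{O(1)}$ in total.

### 5.2 The next instance

**Orientation.** Let $F^*$ be the graph of plain edges inside the pool. We orient an edge of $F^*$ when it is inserted or when one of its ends is touched.

- An edge at a port points toward the port if it is old for that port, and away otherwise. If both ends are ports, use either one.
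- Any other edge of $F$ uses the orientation above.
- Every remaining edge is newly inserted between non-dirty vertices, and is oriented arbitrarily.

A port has at most $kd$ edges that are not old for it. By (P), all out-degrees are $O(q\Delta/K+d)$, and hence at most $\omega=\Lambda\Delta/K$.

**Classes.** Vertices outside the pool are isolated and light in $I_{j+1}$. Heavy pool vertices keep their class. Each light pool vertex either stays light or is *promoted* to class $j+1$.

Let $\theta=\Lambda_j\omega$, and let $g(v)$ count the in-neighbors of $v$ in $F^*$ that stay light. After batch number $s$ we require
$$g(v)\le(4+s/k)\theta\ \text{ if $v$ stays light},\qquad g(v)\ge(2-s/k)\theta\ \text{ if $v$ is promoted}.$$
To restore this, promote all touched vertices of $F^*$, and then switch the status of any violating vertex until none remains.

Call an untouched vertex *switched* if its status changes at least once, and suppose $x$ vertices have switched so far. The counter $g$ of each moved by more than $\theta/k$ during this batch before its first switch. Counters move only through changed edges and through out-edges of touched or switched vertices. Thus
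$$x\theta/k\le b+2\omega\cdot\#\text{touched}+\omega x ,$$
which gives $x=\hat O(b/\theta)$.

For termination, consider the number of edges of $F^*$ with both ends staying light, minus $3\theta$ times the number of vertices staying light. Each switch lowers this potential by at least $\theta/2$. Only touched and switched vertices affect it, each by $O(\Delta)$. The search therefore takes time $bK^{O(1)}$.

The plain edges of $I_{j+1}$ are the edges of $F^*$ whose ends both stay light. Their maximum degree is at most $5\theta+\omega\le\Delta_{j+1}$.

**Options.** Each option $v\to z$ of $I_{j+1}$ *represents* an edge $vu$ of $I_j$, where $z$ is the image of $u$. We drop the option when this edge is deleted, or when $v$, $u$ or $z$ is touched or switched.

A heavy vertex of $I_{j+1}$ is *renewed* if it is touched, is switched, or loses at least $h'/k$ options in the batch. A renewed vertex discards its options and receives $2h'$ new ones, as follows. Every heavy vertex thus always has between $h'$ and $2h'$ options.

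The *candidates* of a promoted vertex are the edges to its in-neighbors that stay light. It has at least $\theta$ candidates, and each vertex is the far end of at most $\omega$ of them.

The candidates of a vertex that is heavy in $I_j$ are its reserved options whose heads lie in the pool or in $S_\sigma$ for an *open* seed $\sigma$. The seed $\sigma_0$ is open from the start. By Lemma 4.1 and (R), some seed gives at least half of these renewed vertices $h/(8q)$ candidates each. We greedily open $O(\log n)$ seeds until all of them have that many. At most $\log^2n$ seeds are ever open. By (R), each vertex is the image of the heads of $O(Kqd)=O(qh/\Lambda_j)$ such candidates.

For each renewed vertex, divide its candidates into $h'\log^2n$ nearly equal groups, and sample one from each. We track two kinds of sums.

- The number of picks with a given image $z$. Its expectation is $O(h'q^2\log^2n/\Lambda_j)$. Over all batches, $z$ therefore receives at most $h'\Lambda/\Lambda_j=h'/\Lambda_{j+1}$ options.
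- The number of picks of a given $v$ with a given image $z$. At most $2K+1$ candidates of $v$ share an image, so the expectation is $O(q\log^2n/\Lambda)\le1$. Hence $v$ picks $\Omega(h'\log n)$ distinct images.

Keep $2h'$ picks of $v$ with distinct images. Every option leads to a larger class, so $I_{j+1}$ is a valid instance.

Each touched or switched vertex causes $O(\Delta_{j+1})$ changes to $I_{j+1}$. Further renewals cost $O(1)$ changes per dropped option. Since $\Delta_{j+1}/d$ is mild, there are $\hat O(b)$ changes in total, computed in time $bK^{O(1)}$.

### 5.3 Lifting a solution

Let $M'$ be a solution of $I_{j+1}$. Replace each of its options by the edge it represents.

For each piece, let $\mathrm{Out}$ contain one vertex per bundle. This vertex is normally the port $z$. However, if $M'$ uses an option $v\to z$ representing an edge $vu$ with $u\ne z$, it is $u$ instead. These vertices are distinct, both sides have equally many, and all lie in sets $S_\sigma$ with $\sigma$ open. Theorem 4.2 supplies a perfect matching on the rest of the piece.

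Let $M$ be the union of these perfect matchings and the lifted edges of $M'$. It is a matching. It covers every vertex outside the pool and every vertex covered by $M'$, and in particular every heavy vertex of $I_j$.

A plain edge of $I_j$ has an end outside the pool, or has a promoted end, or is a plain edge of $I_{j+1}$. In each case $M$ covers one of its ends. So $M$ is a solution.

The sets $\mathrm{Out}$ change in $\hat O(b+b')$ vertices, and new or dissolved pieces have $\hat O(b/d)$ vertices. Theorem 4.2 gives the claimed time and number of changes. This proves Lemma 5.2. ∎

## 6 Putting it all Together

**Lemma 6.1.** A solution of $I_J$ can be maintained with $O(b)$ changes and time $bK^{O(1)}$ per batch of size $b$.

*Proof.* All degrees in $I_J$ are $K^{O(1)}$. Write $h=h_J$. Each heavy vertex keeps a *nominee* among the heads of its options, and nominees are distinct. We cancel a nomination when its edge is deleted or when the nominee receives a new option. A batch thus leaves $O(b)$ heavy vertices without a nominee.

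These vertices choose in rounds. Each samples one of its heads that is not a nominee. We track how often each vertex is picked, and how many picks fall among the heads of each heavy vertex. Each picked vertex is granted to one of those that picked it.

Suppose each heavy vertex has at least $h/2$ heads that are not nominees. Then each vertex is picked at most $2/\Lambda$ times in expectation, and so $O(\log n)$ times. Hence $O(\log^2n)$ rounds suffice. Each round nominates $O(h/\Lambda)$ current heads of any heavy vertex. Since a new option cancels its head's nomination, at most $O(h\log^2n/\Lambda)\le h/2$ of those heads are ever nominees. This maintains the supposition.

In increasing order of class, match each heavy vertex to its nominee unless it has already been matched. One change of nomination affects a chain of at most $J+1$ vertices. Finally, run the folklore algorithm on the plain edges between the light vertices not used so far. ∎

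**Proof of Theorem 2.1.** Pass the batch down through $I_0,\dots,I_J$ using Lemma 5.2. Apply Lemma 6.1, and lift the solution back up. There are $O(1)$ levels, so every level sees $\hat O(b)$ changes to its instance and to its solution. Every level therefore takes time $bK^{O(1)}$. ∎

**Proof of Theorem 1.1.** Store the memory of the batch algorithm in a persistent balanced search tree [DSST89], with a default value for unwritten cells. Any earlier state can then be extended without being destroyed, at $O(\log n)$ worst-case cost per access. Store the edge set persistently as well.

Let $G_t$ be the graph after $t$ updates, and put $T_i=K^{k-i}$. Note that $T_0\ge n^2$. For $1\le i\le k$ and each multiple $t$ of $T_i$, we compute a state $\Sigma_i(t)$ for $G_t$ that has processed at most $i$ batches. Every $\Sigma_i(0)$ is the initial state.

- For $i=1$, apply the single batch $E(G_t)$ to the initial state.
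- For $i>1$, let $t'$ be the largest multiple of $T_{i-1}$ with $t'\le t-T_{i-1}$, or $0$ if there is no nonnegative one. Apply to $\Sigma_{i-1}(t')$ the batch that turns $G_{t'}$ into $G_t$.

In both cases the batch has size at most $2T_{i-1}$.

For $i<k$, spread this computation evenly over the $T_i$ updates following time $t$. The state $\Sigma_{i-1}(t')$ is ready when it is needed. For $i=k$ we have $T_k=1$, and we compute $\Sigma_k(t)$ immediately and output its matching.

Each level costs $(T_{i-1}/T_i)K^{O(1)}=K^{O(1)}$ time per update in the worst case. This is $n^{O(1/\kappa)}$ with an absolute constant in the exponent, so a large enough $\kappa$ gives $O(n^\epsilon)$. The algorithm is uniform in $\kappa$, and its mild parameters are explicit functions of $n$ and $\kappa$. We may thus let $\kappa$ grow slowly enough with $n$ to obtain $n^{o(1)}$.

Finally, suppose two consecutive outputs descend from the same state at level $i-1$ but from different states at level $i$. Their matchings differ in $\hat O(T_{i-1})$ edges. This happens at most $t/T_i$ times in $t$ updates, so the amortized number of changes is $\hat O(K)$. ∎

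**Proof of Corollary 1.2.** Let $\epsilon'>0$ be a sufficiently small constant. By [SS21, Theorem 3], we can maintain an $\alpha(1+\epsilon')$-approximate matching $M_1$ in worst-case time $T+O(1/\epsilon')$, with $O(1/\epsilon')$ changes per update. Treat these changes as part of the updates given to the batch algorithm.

Augment its maximal matching $M$ along every component of $M\triangle M_1$ that is an augmenting path with at most $1/\epsilon'$ edges of $M$. Each change to $M$ or $M_1$ affects $O(1)$ such paths. The result covers every vertex of $M$, so it is maximal. Every other component has at most $1+\epsilon'$ times as many edges of $M_1$ as of $M$, so the result has size at least $|M_1|/(1+\epsilon')$. Apply the background rebuilding above. ∎

## Appendix A: Omitted Proof of Section 3

**Proof of Lemma 3.4.** Form a flow network on $L\cup R$ as follows.

- A vertex $u\in L$ has supply $(t(u)-y(u))^+$ and can absorb $(y(u)-t(u))^++\eta$ units.
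- A vertex $w\in R$ can absorb $T+\eta-y(w)$ units.
- A unit sent from $u$ to $w$ raises the weight of that edge. The weight may rise to $c$ above $y$ on edges of $B$, and may not exceed $y$ elsewhere.
- A unit sent from $w$ to $u$ lowers a positive weight.

A vertex is *saturated* if it can absorb no more. Let $\ell=2\lceil\gamma^{-1}\log n\rceil+4$. Run Dinic's algorithm until no residual path of at most $\ell$ arcs leads from leftover supply to an unsaturated vertex. Let $y'$ be the resulting weighting. Properties 1 and 2 follow directly.

Every vertex can absorb at least $\eta$ units, so at most $f/\eta$ vertices are saturated. A phase scans only arcs leaving saturated vertices. There are at most $\Delta+2D$ of these per vertex, plus at most $\ell f$ arcs in total created by earlier augmentations. The time is therefore $\hat O(f)$.

Suppose $f'>0$. At least $f'$ units of supply are left over, at most $2D$ at each vertex. Let $X_i$ be the set of vertices of $L$ within residual distance $2i$ of leftover supply. Some $i$ with $2i+2\le\ell$ satisfies $|X_{i+1}|\le(1+\gamma)|X_i|$. Put $X=X_i$, and let $Y$ be the set of vertices of $R$ within distance $2i+1$.

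All these vertices are saturated. Hence $f'/(2D)\le|X|\le f/\eta$. Also, $y'(u)\le(1+\gamma)D$ on $X_{i+1}$ and $y'(w)\ge D$ on $Y$.

All weight at $Y$ comes from $X_{i+1}$, so
$$|Y|\le(1+\gamma)^2|X|\le(1+3\gamma)|X| .$$
Every edge of $B$ from $X$ to $R\setminus Y$ has weight at least $c$, so there are at most $2D|X|/c$ of them. Obtain $X'$ by enlarging or shrinking $Y$ to size $|X|$. This adds at most $3\gamma\Delta|X|$ such edges. ∎

## Appendix B: Omitted Proof of Section 4

**Proof of Lemma 4.4.** Assume $\phi\le1$, and let $\ell_0=C\phi^{-1}\log n$ for a large constant $C$.

*Claim.* After deleting any node set $W$, all but at most $20|W|/\phi$ of the original nodes remain and reach one another by paths of at most $2\ell_0$ arcs.

We may assume $|W|\le\phi N/20$. Start with $Y=\emptyset$. Suppose some node outside $W\cup Y$ has an out-ball of radius $\ell_0$, avoiding $W\cup Y$, with at most $N/2$ nodes. Choose a smaller ball around it whose next layer has at most $\phi/8$ times its size. Add that ball to $Y$, and repeat.

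At all times $Y$ has at most $|W|+\phi|Y|/8$ out-neighbors outside itself. If $|Y|\le3N/4$, expansion gives at least $\phi|Y|/3$ of them. So $|Y|\le5|W|/\phi\le N/4$. One more ball keeps $|Y|\le3N/4$, so this bound holds throughout.

Do the same for in-balls. Every node outside $W$ and the two sets $Y$ has an out-ball and an in-ball with more than $N/2$ nodes each. Any two such balls intersect, which proves the claim. Taking $W=\emptyset$ bounds the diameter.

For part 1, work in rounds. In each round, for $i=1,\dots,\ell$ in turn, add a maximal family of node-disjoint paths of at most $2\ell_0$ arcs. These paths go from unrouted nodes of $A_i$ to unused nodes of $B_i$, and avoid the set $W$ of nodes already used in the round. This takes $O(\ell_0)$ blocking-path phases for each $i$.

At the end of the round, for each $i$, either all unrouted nodes of $A_i$ or all unused nodes of $B_i$ are among the exceptions in the claim. There are at least as many of the latter as of the former. So at most $40|W|/\phi$ sources remain unrouted, while the round routed at least $|W|/(2\ell_0+1)$.

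Hence $O(\ell_0\phi^{-1}\log n)$ rounds suffice. The number of rounds also bounds the congestion.

For part 2, do the same with one source set $A$. Allow every node outside $Z$ as an endpoint in every round. The same count applies, because there are at least $N/2\ge|A|$ such nodes. Paths stop when they leave $Z$, so only arcs leaving nodes of $Z$ are scanned. The reverse direction is symmetric. ∎
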